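\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\varepsilon}
\def\pt{\partial}
\def\wtd{\widetilde}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\ro{\mathrm o}
\def\rmm{\mathrm m}
\def\rv{\mathrm v}
\def\rb{\mathrm b}
\DeclareMathOperator{\Ray}{Ray}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

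\title{A cascade of boundary layers down to Kato's scale\\ for the $2d$ Navier-Stokes equations in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider any smooth, bounded, simply connected planar domain and any smooth initial velocity vanishing on its boundary. We prove that, for a generic smooth force independent of the viscosity $\nu$, the vorticity on the wall reaches the size $\nu^{-1+o(1)}$, and the rate of dissipation in Kato's strip reaches $\nu^{o(1)}$. This happens along a sequence $\nu\to0$, at arbitrarily small times. The exponents are optimal for bounded velocities; Prandtl's theory predicts $\nu^{-1/2}$ and $\nu$. The proof constructs arbitrarily many nested boundary layers, each produced by an instability of the previous one.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the vorticity that a no-slip wall creates, at small viscosity, in solutions of
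\begin{equation}\label{NS}
\begin{aligned}
\pt_tu+u\cdot\nabla u+\nabla p&=\nu\Delta u+f,& \nabla\cdot u&=0,\\
u|_{\pt\Omega}&=0,& u|_{t=0}&=u_0,
\end{aligned}
\end{equation}
in a bounded domain $\Omega\subset\RR^2$. Write $u_\nu$ for the solution, $\omega_\nu$ for its vorticity, and $d(x)$ for the distance to $\pt\Omega$. Whether $u_\nu$ converges in $L^\infty(0,T;L^2)$ to the solution of the Euler equations is governed by the two quantities
\begin{equation}\label{WD}
\cW_\nu(t)=\nu\int_{\pt\Omega}|\omega_\nu(t)|\,d\sigma,\qquad
\cD_\nu(t)=\nu\int_{\{d(x)\le\nu\}}|\nabla u_\nu(t)|^2\,dx .
\end{equation}
Kato \cite{Kato} showed that convergence is equivalent to $\int_0^T\cD_\nu\,dt\to0$. The condition $\int_0^T\cW_\nu\,dt\to0$ is sufficient; see \cite[Theorem 1.2]{BNNT}. In a Prandtl layer, $\cW_\nu$ has order $\sqrt\nu$ and $\cD_\nu$ has order $\nu$.

Prandtl's scaling is known to hold for a short time under analyticity assumptions \cite{SC,Mae,NN,KVW,WW}. In particular, Bardos, Nguyen, Nguyen and Titi \cite{BNNT} proved that
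\begin{equation}\label{BNNT}
\|\omega_\nu\|_{L^\infty([0,T]\times\pt\Omega)}\le C\nu^{-1/2}
\end{equation}
if $\pt\Omega$ is analytic, $f=0$, and $u_0$ vanishes on $\pt\Omega$ and is analytic near it. For the inviscid limit, \eqref{BNNT} with any exponent $a<1$ in place of $\frac12$ would be enough. One may therefore ask whether some bound of this kind survives without analyticity. Grenier and Nguyen \cite{GN1,GN2} have proposed a mechanism against it. An instability of the Prandtl layer creates a sublayer of thickness $\nu^{3/4}$, which should be unstable in turn and create one of thickness $\nu^{7/8}$, and so on. They constructed the first sublayer.

Here we construct this cascade to any depth, and conclude that for smooth forces no exponent $a<1$ is possible. No symmetry or instability is assumed of the data. The standing hypotheses are the following.
\begin{itemize}
\item $\Omega$ is bounded and simply connected, with $C^\infty$ boundary.
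\item $u_0\in C^\infty(\overline\Omega)$ is divergence free and vanishes on $\pt\Omega$.
\item $f$ belongs to the Fr\'echet space $\cF$ of fields in $C^\infty([0,1]\times\overline\Omega)$ that vanish to infinite order at $t=0$.
\end{itemize}
With these data the Euler solution is smooth on $[0,1]\times\overline\Omega$.

\subsection{Stream function formulation}\label{sec-stream}

Let $\nabla^\perp=(\pt_2,-\pt_1)$ and $\{\psi,\omega\}=\nabla^\perp\psi\cdot\nabla\omega$, and set
\begin{equation}\label{defN}
\cN(\psi)=\pt_t\Delta\psi+\{\psi,\Delta\psi\}-\nu\Delta^2\psi .
\end{equation}
We say that $\psi$ satisfies the no-slip condition if $\psi=\pt_n\psi=0$ on $\pt\Omega$. Since $\Omega$ is simply connected, $u=\nabla^\perp\psi$ then solves the equations and boundary condition in \eqref{NS}, with vorticity $\omega=\Delta\psi$ and force
\begin{equation}\label{force}
f=\nabla^\perp\Delta^{-1}\cN(\psi),\qquad \|f\|_{C^N}\le C_N\|\cN(\psi)\|_{C^N}.
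\end{equation}
Throughout, $\Delta^{-1}$ is taken with the Dirichlet condition, and $C^N$ norms are in space and time unless a set is indicated.

We use the classical two-dimensional theory \cite{Lad,Sol} in the following form. Fix $\nu>0$ and $p>4$. For $f\in L^p((0,1)\times\Omega)$, the Leray solution of \eqref{NS} is unique, has $\pt_tu,\nabla^2u\in L^p$, and depends continuously on $f$ in these norms. In particular,
\begin{equation}\label{cont}
f\mapsto u_\nu\ \text{ is continuous from }C([0,1]\times\overline\Omega)\text{ to }C([0,1];C^1(\overline\Omega)).
\end{equation}

\subsection{Main results}

\begin{theorem}\label{theo-main}
For every $\Omega$ and $u_0$ as above, there is a dense $G_\delta$ subset $\cG$ of $\cF$ with the following property. For each $f\in\cG$ there are $\nu_j\to0$ and $t_j\to0$ such that $\|u_{\nu_j}-u_0\|_{L^\infty([0,t_j]\times\Omega)}\to0$ and
\begin{equation}\label{main}
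\cW_{\nu_j}(t_j)=\nu_j^{o(1)},\qquad \cD_{\nu_j}(t_j)=\nu_j^{o(1)} .
\end{equation}
In particular, for every $T\in(0,1]$ and every $a<1$,
\[
\limsup_{\nu\to0}\ \nu^a\sup_{t\le T}\|\omega_\nu(t)\|_{L^1(\pt\Omega)}
=\limsup_{\nu\to0}\ \nu^a\sup_{t\le T}\|\nabla u_\nu(t)\|^2_{L^2(\Omega)}=\infty .
\]
\end{theorem}

The theorem applies to every smooth datum covered by \eqref{BNNT}, and $\cG$ contains forces arbitrarily close to zero in $C^\infty$. It will be deduced from the next statement, which holds at every small viscosity.

\begin{theorem}\label{theo-cascade}
Let $\eps>0$ and $N\ge1$. For every sufficiently small $\nu$ there are a force $f\in\cF$ with $\|f\|_{C^N}<\eps$, a time $T\in(0,\eps)$, and a finite union $I\subset\pt\Omega$ of closed arcs, of total length greater than $\nu^\eps$, such that $\|u_\nu-u_0\|_{L^\infty([0,T]\times\Omega)}<\eps$ and
\begin{equation}\label{cascade}
|\omega_\nu(T,x+z\,n(x))|>\nu^{-1+\eps}\qquad\text{for }x\in I,\ 0\le z\le\nu .
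\end{equation}
Here $n$ is the inward unit normal.
\end{theorem}

The upper bounds in \eqref{main} come from a simple estimate, which also shows that bounded flows cannot do better.

\begin{theorem}\label{theo-upper}
Let $f\in\cF$ and $\nu,T\le1$, and suppose that $|u_\nu|\le M$ on $[0,T]\times\Omega$. Then $|\nabla u_\nu|\le C\nu^{-1-\kappa}$ there, for every $\kappa>0$, with $C$ independent of $\nu$ and $T$.
\end{theorem}

\begin{proof}
Let $2<p<\infty$. The Leray projector $\mathbb P$ is bounded on $L^p$. The Stokes operator $S$ generates an analytic semigroup on $\mathbb PL^p$, and its domain consists of the divergence-free fields in $W^{2,p}\cap W_0^{1,p}$ \cite{Giga}. By interpolation, for $q\in\{p,\infty\}$ and $\tau\le1$,
\[
\|\nabla e^{-\tau S}\mathbb Pg\|_{L^q}\le C\tau^{-\frac12-\frac1p+\frac1q}\|g\|_{L^p},\qquad \|\nabla e^{-\tau S}u_0\|_{L^\infty}\le C .
\]
Let $Y=\sup_{t\le T}\|\nabla u_\nu(t)\|_{L^p}$ and $h=c\nu$ with $c\le1$. Duhamel's formula on $[\max(t-h,0),t]$ gives
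\[
\|\nabla u_\nu(t)\|_{L^q}\le C(\nu h)^{-\frac12-\frac1p+\frac1q}\big(1+h(1+Y)\big).
\]
Taking $q=p$ and $c$ small, we get $Y\le C/\nu$. Taking $q=\infty$ then gives $|\nabla u_\nu|\le C\nu^{-1-2/p}$.
\end{proof}

\subsection{Remarks}

Theorem \ref{theo-main} does not decide the inviscid limit in the energy norm. The bursts that we construct are too short to violate Kato's condition, which involves an integral in time. What the theorem excludes is any proof of that limit, for all smooth forces, through a bound on $\cW_\nu$ or $\cD_\nu$ by a positive power of $\nu$ that is uniform in time. The force is essential to our argument, and we have no such result for $f=0$. Its role is to supply tiny seeds and to absorb tiny errors. The large vorticity is made by the wall: without a boundary, the same forces would keep $\omega_\nu$ bounded uniformly in $\nu$.

The closest earlier results are those of Grenier \cite{Gre} and Grenier and Nguyen \cite{GN1,GN2}. In \cite{GN2} the initial datum is an unstable shear layer $U(y/\sqrt\nu)$ on the half-plane. Perturbations of the datum and of the force of size $\nu^N$ are shown to grow to order one in $L^\infty$, with a sublayer of thickness $\nu^{3/4}$. This corresponds to the exponent $a=\frac34$, which to our knowledge is the largest obtained so far. The further stages of the cascade are discussed in \cite{GN2} at the linear level. Concave layers, by contrast, are stable in suitable Gevrey classes \cite{GMM}. Computations of a dipole hitting a wall suggest a transition from Prandtl's scaling to Kato's, driven by a fast instability of the layer \cite{NWKFS}. Vasseur and Yang \cite{VY} bound suitable averages of $\nu\omega_\nu$ on the wall, in weak $L^{3/2}$, uniformly in $\nu$.

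Our construction rests on a property that reproduces itself. At a point where the outer flow has no slip, the velocity profile in the layer vanishes both at the wall and at infinity. Every nonzero analytic profile of this kind has a growing mode with nonzero phase speed (Lemma \ref{lem-unstable}). The sublayer of such a travelling mode again has points without slip, two in each wavelength, and the profile there is nonzero. So the step can be repeated, at all such points of one sign at once. It starts because Kelvin's theorem provides a first point without slip, whatever $u_0$ is. Unlike \cite{GN2}, we give up a small power of $\nu$ in amplitude at each step, and finite expansions then suffice.

Several ideas are borrowed. Approximate solutions of high order built on a growing mode go back to \cite{Gre}. Long-wave expansions of Rayleigh's equation are classical \cite{DH}, and the destabilizing role of an extremum of the profile is known from \cite{CHT,GD}. The splitting into three regions is that of triple-deck theory. Stacking perturbations, each amplified by the previous ones, while the errors are put into the force, is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. Amplified seeds and a smooth residual force also underlie OpenAI's blowup construction for the three-dimensional equations, as presented in \cite{LR}. None of these results is used in the proofs.

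\section{The equations near the wall}

In Sections 2 to 4, $\nu$ runs through a sequence tending to zero. Objects may depend on $\nu$, constants do not, and statements hold for $\nu$ small enough. We fix a small $\eps_0>0$, to be chosen in Section \ref{sec-cascade}, and put
\[
\eta=\nu^{\eps_0}.
\]
We write $f\prec g$ if $|f|\le C_\kappa\nu^{-\kappa}g$ for every $\kappa>0$. We also fix a smooth function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\subsection{Geodesic and scaled coordinates}

Let $\theta$ be the arclength on $\pt\Omega$, $\gamma(\theta)$ the curvature, and $z=d(x)$. For small $z_0$, the pair $(\theta,z)$ is a system of coordinates on the \emph{collar} $\{d\le3z_0\}$, where $J=1-z\gamma(\theta)$ lies in $[\frac12,2]$ and
\begin{equation}\label{geo}
\{f,g\}=J^{-1}(\pt_zf\,\pt_\theta g-\pt_\theta f\,\pt_zg),\qquad
\Delta=J^{-1}\pt_zJ\pt_z+(J^{-1}\pt_\theta)^2 .
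\end{equation}
To \emph{truncate} a function is to multiply it by $\chi(d(x)/z_0)$ and extend it by zero to $\Omega$.

Given a final time $T$, a length $\ell$ and a speed $A$, the \emph{variables of scale $(\ell,A)$} are obtained by dividing lengths by $\ell$ and stream functions by $A\ell$, and by setting $s=A(t-T)/\ell\le0$. We keep the letters $\theta,z$ for the scaled coordinates. Then \eqref{geo} holds with $J=1-\ell z\gamma(\ell\theta)$. Up to the factor $(A/\ell)^2$, the operator \eqref{defN} becomes
\begin{equation}\label{scaledN}
\pt_s\Delta\psi+\{\psi,\Delta\psi\}-\mu^2\Delta^2\psi,\qquad \mu=\Big(\frac{\nu}{A\ell}\Big)^{1/2}.
\end{equation}

\subsection{Instability of profiles without slip}

A \emph{profile} is a sequence $V=V_\nu$ of smooth real functions on $[0,\infty)$ with two properties. First, for some $\beta>0$ and every $j\ge0$, the functions $e^{\beta z}\pt_z^jV_\nu$ are bounded and converge uniformly. Second, the limit $V_0$ is real analytic, is not identically zero, and vanishes at $z=0$. For $\alpha\in\RR$, Rayleigh's operator is
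\[
\Ray_\alpha=(\pt_s+i\alpha V)(\pt_z^2-\alpha^2)-i\alpha V'' .
\]

\begin{lemma}\label{lem-unstable}
Let $V$ be a profile. There are a constant $k>0$, numbers $\lambda=\lambda_\nu\to\lambda_0$ with $\re\lambda_0>0$ and $\im\lambda_0\ne0$, and functions $\varphi=\varphi_\nu$, such that
\[
\Ray_k(e^{\lambda s}\varphi)=0,\qquad\varphi(0)=0,\qquad\varphi'(0)=1,\qquad|\pt_z^j\varphi|\le C_je^{-kz}.
\]
\end{lemma}

\begin{proof}
With $\lambda=-ikc$, the equation reads $\varphi''=(k^2+Q)\varphi$, where $Q=V''/(V-c)$. On a half-line where $|V-c|$ is bounded below, its decaying solution is $\varphi_+=e^{-kz}p$, where
\[
p(z)=1+\int_z^\infty\frac{1-e^{-2k(y-z)}}{2k}\,Q(y)p(y)\,dy .
\]
The fraction lies between $0$ and $y-z$, so this Volterra equation is solved by iteration. The functions $p$ and $p'$ are bounded and holomorphic in $c$. They depend continuously, in the uniform norm, on $V$ and on $k\ge0$. For $k=0$ we have $p=1-V/c$.

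We first treat $V=V_0$. By the symmetry $(V,c,\varphi)\mapsto(-V,-\bar c,\bar\varphi)$, we may assume that $V^*=\max V>0$. Fix $R$ with $V\le V^*/2$ on $[R,\infty)$. In terms of $g=\varphi/(V-c)$ and $h=(V-c)^2g'$, the equation becomes
\begin{equation}\label{gh}
g'=(V-c)^{-2}h,\qquad h'=k^2(V-c)^2g .
\end{equation}
Let $k\to0$ and $c\to V^*$. The decaying solution satisfies $g_+=-c^{-1}e^{-kz}(1+o(1))$ uniformly on $[R,\infty)$. Integrating the equation for $h_+$ from infinity, we obtain
\begin{equation}\label{outer}
h_+(R)/g_+(R)=-k(V^*)^2(1+o(1)).
\end{equation}

The value $V^*$ is attained at finitely many points of $(0,R)$. Let $2q$ be the largest order of vanishing of $V^*-V$ at these points, and let $a=2-\frac1{2q}\in(1,2)$. Write $c=V^*+r\zeta$, with $r\to0^+$ and $\zeta$ in a compact subset of the upper half-plane. Then $|V-c|\ge C^{-1}(r+V^*-V)$. Rescaling near each maximum and using dominated convergence, we find
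\[
\int_0^R\frac{dz}{(V-c)^2}=r^{-a}\big(C_*\zeta^{-a}+o(1)\big),\qquad\int_0^R\frac{dz}{|V-c|^2}\le Cr^{-a}.
\]
Here $C_*>0$, being a sum of integrals $\int_\RR(1+by^{2q})^{-2}dy$ with $b>0$. Choose $k=r^a/(C_*(V^*)^2)$. Let $(g_-,h_-)$ solve \eqref{gh} with value $(0,1)$ at $z=0$. On $[0,R]$ we have $\|g_-\|_\infty\le Ck^{-1}\|h_-\|_\infty$ and $\|h_--1\|_\infty\le Ck^2\|g_-\|_\infty$. Hence $h_-=1+O(k)$ and $k(V^*)^2g_-(R)=\zeta^{-a}+o(1)$. Together with \eqref{outer}, this gives
\[
h_-(R)-g_-(R)\,h_+(R)/g_+(R)\longrightarrow1+\zeta^{-a}.
\]
The left side is holomorphic in $\zeta$, and the limit vanishes at the point $e^{i\pi/a}$ of the upper half-plane. By Hurwitz's theorem, for small $r$ the two solutions are proportional for some $c_0$ with $\im c_0>0$ and $\re c_0>0$. Fix such an $r$, and with it $k$.

The holomorphic function $c\mapsto p(0)$ associated with $V_0$ thus vanishes at $c_0$, and it tends to $1$ as $c\to i\infty$. By Hurwitz's theorem again, the function associated with $V_\nu$ has a zero $c_\nu\to c_0$. The corresponding numbers $\varphi_+'(0)$ have a nonzero limit, by uniqueness for the differential equation. We take $\varphi=\varphi_+/\varphi_+'(0)$. Its higher derivatives are bounded using the equation.
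\end{proof}

\subsection{Two linear problems on the half-line}

For $m,\beta>0$, let $X_{m,\beta}$ be the Fr\'echet space of smooth functions on $\{s\le0,\ z\ge0\}$ all of whose derivatives are $O(e^{ms-\beta z})$. In the next lemma no initial condition is imposed, and for that reason unstable modes cause no loss.

\begin{lemma}\label{lem-Ray}
Let $V$ be a profile, $\alpha\in\RR$ and $\beta>0$. There are $\beta'>0$ and linear maps $F\mapsto\phi$ from $X_{\beta,\beta}$ to $X_{\beta',\beta'}$, continuous uniformly in $\nu$, such that $\Ray_\alpha\phi=F$. If $\alpha\ne0$, then also $\phi|_{z=0}=0$.
\end{lemma}

\begin{proof}
For $\alpha=0$, integrate once from $s=-\infty$ and twice from $z=\infty$. Let $\alpha\ne0$, and decrease $\beta$ so that $\beta<|\alpha|$. Let $E$ be the Banach space of continuous functions of $z$ with norm $\sup e^{\beta z}|\cdot|$, and let $K$ be the Dirichlet inverse of $\pt_z^2-\alpha^2$. For $w\in E$, the function $Kw$ and its first two derivatives lie in $E$. With $\phi=Kw$, the equation is
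\[
\pt_sw=L_\nu w+F,\qquad L_\nu=-i\alpha V+i\alpha V''K .
\]
The operators $L_\nu$ are bounded on $E$ and converge in norm to $L_0$. The first term of $L_0$ has as its spectrum a segment of the imaginary axis, and the second term is compact. By the analytic Fredholm theorem, the spectrum of $L_0$ is countable off that segment. Choose $\beta'\in(0,\beta)$ such that it misses the line $\{\re=\beta'\}$.

Let $\Pi_\mp$ be the spectral projections of $L_\nu$ to the left and to the right of this line. They are given by integrals over fixed contours. So there is $c>0$ such that, uniformly in $\nu$, $\|e^{\tau L_\nu}\Pi_\mp\|\le Ce^{\beta'\tau-c|\tau|}$ for $\pm\tau\ge0$. Therefore
\[
w(s)=\int_{-\infty}^se^{(s-s')L_\nu}\Pi_-F(s')\,ds'-\int_s^0e^{(s-s')L_\nu}\Pi_+F(s')\,ds'
\]
is a solution with $\|w(s)\|_E\le Ce^{\beta's}$. It also satisfies
\[
w(s)=\int_{-\infty}^se^{-i\alpha V(s-s')}\,(F+i\alpha V''Kw)(s')\,ds'.
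\]
Since $K$ gains two derivatives, this identity bounds all $z$-derivatives of $w$ by induction. The powers of $s-s'$ that appear are integrable against $e^{\beta's'}$. The equation then bounds the $s$-derivatives.
\end{proof}

\begin{lemma}\label{lem-heat}
Let $\cH_c=\pt_s-cZ\pt_Z-\pt_Z^2$ with $c\in\{0,\frac12\}$. Let $F(s,Z)$ belong to $X_{m,\beta}$, and let all derivatives of $g(s)$ be $O(e^{ms})$. Then the problem $\cH_cv=F$, $v|_{Z=0}=g$ has a unique solution with $v=O(e^{ms})$. It belongs to $X_{m,\beta'}$ for some $\beta'=\beta'(m,\beta)>0$, and depends continuously on $(F,g)$.
\end{lemma}

\begin{proof}
Decrease $\beta$ so that $\beta^2<m$. Then $\cH_ce^{ms-\beta Z}\ge(m-\beta^2)e^{ms-\beta Z}$. Solve the problem starting from a time $s_0$ and let $s_0\to-\infty$. The maximum principle gives existence, uniqueness, and $|v|\le Ce^{ms-\beta Z}$. The same bound holds for each $\pt_s^iv$, since $\pt_s$ commutes with $\cH_c$. The equation, with interpolation on intervals of length $(1+Z)^{-1}$, bounds the $Z$-derivatives with a loss of powers of $1+Z$. So $\beta'=\beta/2$ will do.
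\end{proof}

We shall apply both lemmas with $\theta$ as a parameter. The solution operators commute with $\pt_\theta$ and preserve supports in $\theta$.

\section{Three-deck function spaces}

\subsection{Layers}

We work in variables of scale $(\ell,A)$, with a further small parameter $\delta$. A function $f$ on the collar is \emph{slow with weight $w$} if
\[
\pt_s^i\pt_\theta^j\pt_z^mf\prec\delta^jw\qquad\text{for all }i,j,m\ge0 .
\]
It is \emph{slow with polynomial weight} if each of these bounds holds with $w=(1+|s|+z)^C$, for some $C=C(i,j,m)$. The letter $\beta$ denotes positive constants, which are independent of $i,j,m$ and may decrease from line to line.

\begin{definition}\label{def-layer}
Let $A\le1$, $\ell\le\eta\delta$ and $\delta\le\eta A$. Let $I$ be a finite union of disjoint arcs $\{|\theta-\theta_i|\le2/\delta\}$, all lying in one half of the boundary. A smooth function $\Psi$ on $\{s\le0\}$ that satisfies the no-slip condition is a \emph{layer}, with parameters $(\ell,A,\delta)$ and profile $V$ on $I$, if the following hold.
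\begin{itemize}
\item[(L1)] $A\Psi=\Psi^\ro+\Psi^\rmm$, where $\pt_s^i\nabla^{j+1}\Psi^\ro\prec\delta^j$ in the whole domain for all $i,j\ge0$, and $\Psi^\rmm$ is slow with weight $e^{-\beta z}$ and vanishes where $d\ge2z_0$.
\item[(L2)] For $\theta\in I$, the function $\eta^{-1}(\pt_z\Psi-V(z))$ is slow with polynomial weight.
\end{itemize}
\end{definition}

A layer is not required to solve any equation. We regard $\theta$ as a real variable on $I$, and write $|I|$ for the length of $I$ in the original variables.

In the rest of this section we fix a layer $\Psi$ with
\begin{equation}\label{mu}
\mu\le\eta^3A,
\end{equation}
and we take $k,\lambda,\varphi$ from Lemma \ref{lem-unstable}.

\subsection{Spaces of perturbations and errors}

Perturbations will have an outer part of scale $1/\delta$, a main part of scale $1$, and a viscous part of thickness $\mu$. We put $Z=z/\mu$ and use the following classes.
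\begin{itemize}
\item $\cO$ consists of the functions, or vector fields, with $\pt_s^i\nabla^jf\prec\delta^je^{\beta s}$ in the whole domain.
\item $\cM^\sharp$ consists of the real sums $\sum_{|l|\le L}e^{ilk\theta}f_l$ on the collar, with $L$ independent of $\nu$. The \emph{amplitudes} $f_l$ are slow with polynomial weight, and are supported in $\{\theta\in I\}$ when $l\ne0$.
\item $\cM$ is the subclass in which the amplitudes are slow with weight $e^{\beta(s-z)}$ and vanish where $d\ge2z_0$.
\item $\cV^\sharp$ and $\cV$ are defined like $\cM^\sharp$ and $\cM$, with $Z$ in place of $z$ in the derivatives and in the weights.
\end{itemize}
The amplitudes, like the decompositions below, are carried along as part of the data. The $j$-th derivatives of the coordinate map and of its inverse are $O(\ell^{j-1})$, and $\ell\le\delta$. So an element of $\cO$, restricted to the collar, is slow with weight $e^{\beta s}$. We count it as an amplitude with $l=0$. Leibniz's rule and \eqref{geo} give
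\begin{equation}\label{rules}
\cO\subset\cM^\sharp\subset\cV^\sharp,\qquad\{\cM^\sharp,\cM\}\subset\cM,\qquad\{\cV^\sharp,\cV\}\subset\mu^{-1}\cV .
\end{equation}
Integration in $Z$ shows that
\begin{equation}\label{hardy}
\pt_zf\in\cV^\sharp\ \text{ and }\ f_l|_{z=0}=0\text{ for all }l\quad\Longrightarrow\quad f\in\mu\cV^\sharp .
\end{equation}
By (L1), the functions $A\pt_z\Psi$ and $A\Delta\Psi$ are slow with weight $1$. The no-slip condition and \eqref{hardy} therefore give
\begin{equation}\label{Psi}
A\Psi\in\cM^\sharp,\qquad A\pt_z\Psi\in\mu\cV^\sharp,\qquad A\Psi\in\mu^2\cV^\sharp .
\end{equation}

The class $\cP$ of \emph{perturbations} consists of the sums
\[
\psi=\psi^\ro+\psi^\rmm+\mu\psi^\rv,\qquad\nabla\psi^\ro\in\cO,\quad\psi^\rmm\in\cM,\quad\psi^\rv\in\cV,
\]
such that each amplitude of $\psi$ satisfies the no-slip condition. The class of \emph{errors} is
\[
\cR=\dv\cO+\cM+\mu^{-1}\cV .
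\]
For $\psi\in\cP$, the trace of $\psi^\ro$ equals that of $-\psi_0^\rmm-\mu\psi_0^\rv$. Integrating in $z$, and using \eqref{hardy}, we conclude that
\begin{equation}\label{Pprop}
\psi^\ro\text{ is slow with weight }e^{\beta s}(1+z),\qquad\psi\in\mu\cV^\sharp .
\end{equation}

\subsection{Bilinear estimates}

\begin{lemma}\label{lem-bilinear}
If $\psi,\phi\in\cP$, then $\{\psi,\Delta\phi\}\in\cR$.
\end{lemma}

\begin{proof}
We have $\Delta\phi^\ro\in\cO$, $\Delta\phi^\rmm\in\cM$ and $\Delta(\mu\phi^\rv)\in\mu^{-1}\cV$. By \eqref{rules} and \eqref{Pprop},
\begin{align*}
\{\psi^\ro,\Delta\phi^\ro\}=\dv(\Delta\phi^\ro\,\nabla^\perp\psi^\ro)&\in\dv\cO,\\
\{\psi^\rmm,\Delta\phi^\ro\}+\{\psi^\ro+\psi^\rmm,\Delta\phi^\rmm\}&\in\cM,\\
\{\mu\psi^\rv,\Delta\phi^\ro+\Delta\phi^\rmm\}+\{\psi,\Delta(\mu\phi^\rv)\}&\in\mu^{-1}\cV .
\end{align*}
The three lines add up to $\{\psi,\Delta\phi\}$.
\end{proof}

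\subsection{Linear estimates near a layer}

The linearization of \eqref{scaledN} at $\Psi$ is
\[
\cL\psi=\pt_s\Delta\psi-\mu^2\Delta^2\psi+\{\Psi,\Delta\psi\}+\{\psi,\Delta\Psi\}.
\]

\begin{lemma}\label{lem-principal}
For $\psi\in\cP$, modulo $\eta\cR$,
\begin{equation}\label{principal}
\cL\psi\equiv\pt_s\Delta\psi^\ro+\sum_le^{ilk\theta}\Ray_{lk}\psi^\rmm_l+\mu^{-1}\pt_Z\cH_0\pt_Z\psi^\rv .
\end{equation}
\end{lemma}

\begin{proof}
Recall that $\delta/A\le\eta$ and $\mu/A\le\eta$.

\emph{Outer part.} We have $\mu^2\Delta^2\psi^\ro\in\mu^2\dv\cO$. Next,
\[
\{\Psi^\ro,\Delta\psi^\ro\}+\{\psi^\ro,\Delta\Psi^\ro\}=\dv(\Delta\psi^\ro\,\nabla^\perp\Psi^\ro+\Delta\Psi^\ro\,\nabla^\perp\psi^\ro)\in\delta\dv\cO .
\]
In $\{\Psi^\rmm,\Delta\psi^\ro\}+\{\psi^\ro,\Delta\Psi^\rmm\}$, all factors are slow and each term contains a $\theta$-derivative. The factor coming from $\Psi^\rmm$ decays in $z$, and the one coming from $\psi^\ro$ decays in $s$. So this sum lies in $\delta\cM$. After division by $A$, both contributions lie in $\eta\cR$.

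\emph{Main part.} We have $\mu^2\Delta^2\psi^\rmm\in\mu^2\cM$. In the other terms, we replace $J$ by $1$ and drop each $\theta$-derivative that falls on an amplitude or on $\Psi$. By \eqref{Psi}, the resulting errors lie in $(\delta/A)\cM$. What remains is
\[
\sum_le^{ilk\theta}\Big[(\pt_s+ilk\,\pt_z\Psi)(\pt_z^2-l^2k^2)\psi^\rmm_l-ilk\,\pt_z^3\Psi\;\psi^\rmm_l\Big].
\]
The layer enters only for $l\ne0$, and these amplitudes are supported in $\{\theta\in I\}$. By (L2), we may replace $\pt_z\Psi$ by $V$ at the cost of an error in $\eta\cM$.

\emph{Viscous part.} By \eqref{geo}, $(\pt_s-\mu^2\Delta)\Delta(\mu\psi^\rv)$ equals the last term of \eqref{principal} modulo $\cV$. By \eqref{rules} and \eqref{Psi}, both $\{\Psi,\Delta(\mu\psi^\rv)\}$ and $\{\mu\psi^\rv,\Delta\Psi\}$ lie in $A^{-1}\cV\subset\eta\mu^{-1}\cV$.
\end{proof}

Let $\chi_I(\theta)=\sum_i\chi(\delta(\theta-\theta_i))$. This function is slow and supported in $I$.

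\begin{proposition}\label{prop-inverse}
For every $G\in\cR$ there is $\psi\in\cP$ with $\cL\psi-G\in\eta\cR$. Moreover, there is $\psi_*\in\cP$ such that $\cL\psi_*\in\eta\cR$ and
\begin{equation}\label{seed}
\pt_z\psi_*-\im\Big[\chi_I\,e^{\lambda s+ik\theta}\big(1-e^{-\sqrt\lambda Z}\big)\Big]\in\mu\cV^\sharp,\qquad\re\sqrt\lambda>0 .
\end{equation}
\end{proposition}

\begin{proof}
Write $G=\dv F+G^\rmm+\mu^{-1}G^\rv$. We invert the three terms of \eqref{principal} in turn, and then correct the traces.

\emph{Step 1.} Let $\psi^\ro=\Delta^{-1}\dv\int_{-\infty}^sF\,ds'$. The operator $\nabla\Delta^{-1}\dv$ commutes with dilations. By Schauder's estimates, it is bounded on $C^{j,\kappa}(\overline\Omega)$ for $j\ge0$ and $0<\kappa<1$. In the original space variables, the $C^{j,\kappa}$ norm of $\pt_s^iF$ is $\prec(\delta/\ell)^{j+\kappa}e^{\beta s}$, and $1\le\delta/\ell\le\nu^{-1}$. As $\kappa$ is arbitrary, $\nabla\psi^\ro\in\cO$.

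\emph{Step 2.} Solve $\Ray_{lk}\psi_l^\rmm=G_l^\rmm$ by Lemma \ref{lem-Ray}. Then $\psi^\rmm_l|_{z=0}=0$ for $l\ne0$.

\emph{Step 3.} For each $l$, use Lemma \ref{lem-heat} to solve
\[
\cH_0v_l=-\int_Z^\infty G_l^\rv\,dZ',\qquad v_l|_{Z=0}=-\pt_z(\psi^\ro+\psi^\rmm)_l|_{z=0},
\]
and set $\psi_l^\rv=-\int_Z^\infty v_l\,dZ'$. In Steps 2 and 3 we solve for $l\ge0$ and take conjugates for $l<0$. We then truncate $\psi^\rmm$ and $\psi^\rv$. The resulting errors are supported where $z\ge z_0/\ell$, so they lie in $\eta\cR$ by exponential decay.

\emph{Step 4.} Each amplitude of the sum now has zero normal derivative at the wall. To remove the traces, we subtract
\[
\psi_0^\rmm(s,\theta,0)\chi(\delta z)\ \text{ from }\psi^\ro,\qquad\mu\psi^\rv(s,\theta,0)\chi(z)\ \text{ from }\psi^\rmm .
\]
Both functions have zero normal derivative at the wall. The first is supported in the collar, because $\ell/\delta\le\eta$, and its gradient lies in $\delta\cO$. The second lies in $\mu\cM$. So they change the right side of \eqref{principal} by an element of $\eta\cR$. We have obtained $\psi\in\cP$, and Lemma \ref{lem-principal} gives the first claim.

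For the second claim, take $\psi^\ro=0$ and
\[
\psi^\rmm=\im\big[\chi_Ie^{\lambda s+ik\theta}\varphi(z)\big],\qquad
\psi^\rv=\im\big[\chi_Ie^{\lambda s+ik\theta}\lambda^{-1/2}e^{-\sqrt\lambda Z}\big].
\]
The right side of \eqref{principal} vanishes for this choice, and so does the normal derivative of each amplitude at the wall. Truncating and applying Step 4, we get $\psi_*$. Finally, \eqref{seed} follows from $\varphi'(0)=1$ and \eqref{hardy}.
\end{proof}

\section{Nonlinear analysis}

\subsection{From one layer to the next}

The following proposition is the inductive step of the cascade.

\begin{proposition}\label{prop-key}
Let $\Psi$ be a layer satisfying \eqref{mu}, and let $N\ge1$. There is a layer $\wtd\Psi$, with profile $\wtd V$ on a set $\wtd I$, such that
\begin{equation}\label{newpar}
\wtd\ell=\mu\ell,\qquad\wtd A=\eta A,\qquad\wtd\delta=\mu/\eta,\qquad|\wtd I|\ge c\eta|I|,\qquad\wtd V_0'(0)\ne0 .
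\end{equation}
In the original variables, for $t\le T$ and all $\alpha$,
\begin{equation}\label{newbounds}
\|\cN(\wtd\Psi)-\cN(\Psi)\|_{C^N}\le\nu,\qquad
\pt_{t,x}^\alpha\nabla(\wtd\Psi-\Psi)\prec\eta\,\nu^{-|\alpha|}e^{\beta A(t-T)/\ell}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Construction.} In the variables of scale $(\ell,A)$, adding $\psi$ to $\Psi$ changes \eqref{scaledN} by
\[
\mathcal E(\psi)=\cL\psi+\{\psi,\Delta\psi\}.
\]
We claim that for each $m\ge2$ there is $\psi\in\eta\psi_*+\eta^2\cP$ with $\mathcal E(\psi)\in\eta^m\cR$. For $m=2$, take $\psi=\eta\psi_*$ and use Lemma \ref{lem-bilinear}. Given $\psi$ at order $m$, Proposition \ref{prop-inverse} provides $\phi\in\eta^m\cP$ with $\mathcal E(\psi)+\cL\phi\in\eta^{m+1}\cR$. The remaining terms of $\mathcal E(\psi+\phi)$ are
\[
\{\psi,\Delta\phi\}+\{\phi,\Delta\psi\}+\{\phi,\Delta\phi\},
\]
and they lie in $\eta^{m+1}\cR$ by Lemma \ref{lem-bilinear}. This proves the claim.

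Since $\ell,A,\mu\le1$, each of $\ell$, $\mu\ell$ and $\ell/A$ is at least $\nu$. A derivative in the original variables thus costs at most $\nu^{-1}$, and the factor $(A/\ell)^2\mu^{-1}$ is at most $\nu^{-3}$. We fix $m$ with $\eps_0m>N+5$ and put $\wtd\Psi=\Psi+\psi$. Then \eqref{newbounds} holds.

\emph{The new variables.} The variables of scale $(\wtd\ell,\wtd A)$ are
\[
\wtd s=\eta s/\mu,\qquad\wtd\theta=\theta/\mu,\qquad\wtd z=Z,
\]
and in them the stream function is $(\Psi+\psi)/(\eta\mu)$. The inequalities $\wtd\ell\le\eta\wtd\delta$ and $\wtd\delta\le\eta\wtd A$ follow from $\ell\le1$ and \eqref{mu}. We have
\begin{equation}\label{newder}
\pt_{\wtd\theta}=\eta\wtd\delta\,\pt_\theta,\qquad\pt_{\wtd s}=(\mu/\eta)\pt_s,\qquad\mu/\eta\le\eta .
\end{equation}
So every element of $\cV^\sharp$, oscillating factors included, is slow with polynomial weight in the new variables. Likewise, every element of $\cV$ is slow with weight $e^{-\beta\wtd z}$.

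To verify (L1), take
\[
\wtd\Psi^\ro=\mu^{-1}A(\Psi+\psi^\ro+\psi^\rmm),\qquad\wtd\Psi^\rmm=A\psi^\rv .
\]
The second function has the required bounds by what we have just said. The gradient of the first in the new variables is $A\nabla(\Psi+\psi^\ro+\psi^\rmm)$. All derivatives of this field in the old variables are $\prec1$, and each new space derivative gains a factor $\mu\le\wtd\delta$.

\emph{The new profile.} The tangential velocity in the new variables is $\eta^{-1}\pt_z(\Psi+\psi)$. By \eqref{Psi} and \eqref{mu}, $\eta^{-1}\pt_z\Psi\in\eta\cV^\sharp$. Also $\pt_z\cP\subset\cV^\sharp$. So \eqref{seed} yields
\begin{equation}\label{newvel}
\eta^{-1}\pt_z(\Psi+\psi)-\im\Big[\chi_I\,e^{\lambda s+ik\theta}\big(1-e^{-\sqrt\lambda Z}\big)\Big]\in\eta\cV^\sharp .
\end{equation}
Consider the points of $(2\pi/k)\ZZ$ that lie within $1/(2\delta)$ of one of the centers $\theta_i$. Let $\wtd I$ be the union of the arcs of half-length $2\eta$ about them. These arcs are disjoint, they have half-length $2/\wtd\delta$ in the new variables, and $|\wtd I|\ge c\eta|I|$. On $\wtd I$ we have $\chi_I=1$. By \eqref{newder}, the function $\eta^{-1}(e^{\lambda s+ik\theta}-1)$ is slow there, with weight $1+|\wtd s|$. Hence \eqref{newvel} gives (L2) with
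\[
\wtd V(Z)=-\im e^{-\sqrt\lambda Z}=e^{-(\re\sqrt\lambda)Z}\sin\big((\im\sqrt\lambda)Z\big).
\]
Since $\re\lambda_0>0$ and $\im\lambda_0\ne0$, this is a profile, and $\wtd V_0'(0)=\im\sqrt{\lambda_0}\ne0$.
\end{proof}

\subsection{The first layer}

We now find a layer in the flow that starts from $u_0$. The final time is $T=\eta$ from here on.

\begin{proposition}\label{prop-first}
Let $N\ge1$ and $\eps_0\le(4N+12)^{-1}$. After passing to a subsequence, there is a smooth function $\Psi$ on $(0,T]\times\overline\Omega$, satisfying the no-slip condition, with the following properties.
\begin{itemize}
\item[(i)] $|\nabla^\perp\Psi-u_0|\le C\sqrt t$ and $|\nabla^2\Psi|\le C\nu^{-1/2}$.
\item[(ii)] All derivatives of $\cN(\Psi)$ of order at most $N$ are bounded by $Ct$.
\item[(iii)] For $t\ge T/2$, $\Psi$ coincides with a layer for which $\ell=\sqrt{\nu T}$, $\eta^{N+2}\le A\le1$ and $|I|=4\eta A$.
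\end{itemize}
\end{proposition}

\begin{proof}
Steps 1 to 3 are carried out in the original variables.

\emph{Step 1: the outer flow.} Let $u_0=\nabla^\perp\psi_0$ with $\psi_0|_{\pt\Omega}=0$. The Taylor coefficients of the unforced Euler solution are given by
\[
\psi_{m+1}=-\frac1{m+1}\Delta^{-1}\sum_{i+j=m}\{\psi_i,\Delta\psi_j\}.
\]
Each bracket is the divergence of a field tangent to $\pt\Omega$. Therefore $U_m=\pt_z\psi_m|_{z=0}$ has zero mean on $\pt\Omega$, and $U_0=0$. Let $M=N+1$, let $\phi$ be the truncation of $z$, and put
\[
\Phi=\sum_{m=0}^Mt^m\psi_m+t^{M+1}(1-t/T)\,\phi,\qquad G_0=\pt_t\Delta\Phi+\{\Phi,\Delta\Phi\}.
\]
For $t\le T$ we have $|(t\pt_t)^i\nabla^jG_0|\le Ct^M$. So $G_0$ obeys the bound in (ii). The slip velocity of $\Phi$ is
\[
U(t,\theta)=\sum_{m=1}^{M+2}c_m(\theta)(t/T)^m,
\]
where $c_m=T^mU_m$ for $m\le M$, and $c_{M+1}=-c_{M+2}=T^{M+1}$. The function $U(T,\cdot)$ has zero mean, so it vanishes at some point $\theta_*$. We set $A=\max_m|c_m(\theta_*)|$. Then $T^{M+1}\le A\le CT$.

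\emph{Step 2: the expansion for short times.} Let $\rho=\sqrt{\nu t}$, and in this proof let $Z=z/\rho$. Denote by $\cO_m$ the class of functions with $|(t\pt_t)^i\nabla^jf|\le Ct^m$. Denote by $\cB_m$ the class of functions of $(t,\theta,Z)$ with
\[
|(t\pt_t)^i\pt_\theta^j\pt_Z^lg|\le Ct^me^{-\beta Z}.
\]
In the variable $s=\log(t/T)$, the operator $t(\pt_t-\nu\pt_z^2)$ becomes $\cH=\cH_{1/2}$.

We look for $\Psi=\Psi^\ro+\rho\Psi^\rb$ satisfying the no-slip condition, with $\Psi^\ro-\Phi\in\sqrt\nu\,\cO_{1/2}$ and with $\Psi^\rb\in\cB_{1/2}$ truncated. Define
\[
G^\ro=t\big(\cN(\Psi^\ro)-G_0\big),\qquad G^\rb=\rho t\big(\cN(\Psi)-\cN(\Psi^\ro)\big),
\]
and
\[
v=\pt_Z\Psi^\rb,\qquad w=\rho^{-1}\pt_\theta\Psi=\int_0^Z\pt_\theta\pt_z\Psi\,dZ'.
\]
By \eqref{geo},
\begin{equation}\label{Gb}
G^\rb=\pt_Z\cH v+t\big(\pt_z\Psi\;\pt_\theta\pt_Zv-w\,\pt_Z^2v\big)+\rho\,Q .
\end{equation}
Here $Q$ is a finite sum of derivatives of $\Psi^\rb$ in $t\pt_t,\pt_\theta,\pt_Z$. Each is multiplied by a coefficient of polynomial growth in $Z$, and possibly by one of $\pt_z\Psi$, $w$, or a derivative of $\Psi^\ro$.

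Given a function $\psi^\ro$ vanishing on $\pt\Omega$ and a source $F$, we \emph{complete} $\psi^\ro$ as follows. We solve $\cH\dot v=F$ with $\dot v|_{Z=0}=-\pt_z\psi^\ro|_{z=0}$ by Lemma \ref{lem-heat}. We let $\psi^\rb$ be the truncation of $-\int_Z^\infty\dot v\,dZ'$. We then subtract from $\psi^\ro$ the truncation of $\rho\psi^\rb|_{Z=0}$. The resulting sum $\psi^\ro+\rho\psi^\rb$ satisfies the no-slip condition. If the source and the boundary value have order $t^m$ with $m>0$, then $\psi^\rb\in\cB_m$. In that case the subtracted function lies in $\rho\cO_m=\sqrt\nu\,\cO_{m+1/2}$, and the truncation changes $\cH\pt_Z\psi^\rb$ by an element of $\rho\cB_m$.

We start by completing $\Phi$ with $F=0$. Since $U=O(t)$, this gives, for $m=\frac12$,
\begin{equation}\label{Pm}
G^\ro\in\sqrt\nu\,\cO_m,\qquad G^\rb\in\cB_m .
\end{equation}
Suppose that \eqref{Pm} holds for some $m\ge\frac12$. We add to $\Psi$ the completion of
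\[
\psi^\ro=-\Delta^{-1}\int_0^tG^\ro\,\frac{dt'}{t'}\in\sqrt\nu\,\cO_m,\qquad\text{with}\quad F=\int_Z^\infty G^\rb\,dZ'.
\]
The terms $t\pt_t\Delta\psi^\ro$ and $\pt_Z\cH\dot v$ cancel $G^\ro$ and $G^\rb$. The subtracted trace contributes an element of $\sqrt\nu\,\cO_{m+1/2}$ to $G^\ro$. Every other change in $G^\ro$ and in \eqref{Gb} carries an extra factor $t$ or $\rho$. So \eqref{Pm} now holds with $m+\frac12$.

We stop at a large order $K\ge M+2$. Property (i) follows from the form of $\Psi$. Since $\rho\ge\sqrt\nu\,t$, the derivatives of order at most $N$ of
\[
\cN(\Psi)-G_0=t^{-1}(G^\ro+\rho^{-1}G^\rb)
\]
are bounded by $Ct^{K-1}(\sqrt\nu\,t)^{-N-1}$. As $t\le\nu^{\eps_0}$, this is at most $Ct$ when $K$ is large. This proves (ii).

\emph{Step 3: the profile at $\theta_*$.} For $m\ge1$, let $E_m(Z)$ be the multiple of
\[
\int_Z^\infty(y-Z)^{2m}e^{-y^2/4}\,dy
\]
with $E_m(0)=1$. The function $t^mE_m(z/\rho)$ is a multiple of the heat evolution of $(-z)_+^{2m}$. Hence $E_m''+\frac Z2E_m'=mE_m$. The $E_m$ are therefore linearly independent. They are entire, and they have Gaussian decay as $Z\to+\infty$, as do their derivatives. The function
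\[
v_0=-\sum_mc_m(\theta_*)(t/T)^mE_m(Z)
\]
solves $\cH v_0=0$ with boundary value $-U(t,\theta_*)$.

We must show that $v_0$ dominates the nonlinear terms at $\theta_*$, although $A$ may be as small as $T^{M+1}$. Let $\cB^*$ be the class of sequences that are bounded in $X_{1/2,\beta}$ for some $\beta$. We have
\begin{equation}\label{uz}
\pt_z\Psi=U+v+O\big(\sqrt{\nu t}\,(1+Z)\big),
\end{equation}
and this may be differentiated by $t\pt_t$, $\pt_\theta$ and $\pt_Z$. Also $\sqrt\nu+T^K\le2T^{M+2}\le2TA$. So \eqref{Gb} and \eqref{Pm} give, at $\theta=\theta_*$,
\[
\pt_Z\cH(v-v_0)+t\big((U+v)\,\pt_\theta\pt_Zv-w\,\pt_Z^2v\big)\in TA\,\cB^* .
\]
Moreover, the boundary value of $v-v_0$ and its $s$-derivatives are $O(TAe^{s/2})$. Each term in the bracket contains a factor $U$, $v$ or $\pt_Z^2v$ that is not differentiated in $\theta$.

Suppose that $v(\cdot,\theta_*,\cdot)\in\sigma\cB^*$ for some $\sigma\ge A$. Then $\cH(v-v_0)\in T\sigma\cB^*$, by integration from $Z=\infty$. Lemma \ref{lem-heat} gives $v-v_0\in T\sigma\cB^*$. Since $v_0\in A\cB^*$, we may replace $\sigma$ by $\max(A,T\sigma)$. Starting from $\sigma=1$, we reach $\sigma=A$ in at most $M+1$ steps. Thus $v-v_0\in TA\,\cB^*$ at $\theta_*$.

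Recall that $U(T,\theta_*)=0$ and $T=\eta$. By \eqref{uz},
\begin{equation}\label{firstprofile}
A^{-1}\pt_z\Psi(T,\theta_*,\cdot)=V(Z)+O\big(\eta(1+Z)\big),\qquad V=-\sum_m\frac{c_m(\theta_*)}AE_m,
\end{equation}
and the same holds for all $Z$-derivatives. The coefficient vectors of $V$ have maximum norm one, so they converge along a subsequence to a nonzero vector. Also $V(0)=0$. Along this subsequence, $V$ is a profile.

\emph{Step 4: the layer.} Multiply $\Psi$ by a smooth function of $t/T$ that vanishes for $t\le T/4$ and equals one for $t\ge T/2$. Take $\ell=\sqrt{\nu T}$ and $\delta=\ell/(\eta A)$. Let $I$ be the arc about $\theta_*$ whose half-length is $2\eta A$ in the original variables. Our assumption on $\eps_0$ gives $\ell\le\eta^2A^2$. Hence $\ell\le\eta\delta$ and $\delta\le\eta A$.

In the variables of scale $(\ell,A)$, each $\theta$-derivative gains a factor $\ell=\eta A\delta$, and so does each space derivative of the outer velocity. Each $s$-derivative gains $\ell/(AT)\le\eta A$. The decomposition $\Psi^\ro+\rho\Psi^\rb$ therefore gives (L1). The scaled tangential velocity and its $z$-derivatives are $O(A^{-1})$. By the same gains, any derivative of it that involves $s$ or $\theta$ is $O(\eta\delta^j)$, where $j$ is the number of $\theta$-derivatives. Integrating from the point $(s,\theta)=(0,\theta_*)$ and using \eqref{firstprofile}, we obtain (L2).
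\end{proof}

\subsection{Proof of Theorem \ref{theo-cascade}}\label{sec-cascade}

It is enough to show that every sequence $\nu\to0$ has a subsequence along which the conclusion holds. Fix $n\ge2$ with $2^{-n}<\eps$. Below, the constants in $O(\eps_0)$ depend only on $n$ and $N$.

Let $\Psi$ be given by Proposition \ref{prop-first}, and let $\Psi_1$ be the layer in part (iii). We wish to apply Proposition \ref{prop-key} $n-1$ times, obtaining layers $\Psi_2,\dots,\Psi_n$. By \eqref{newpar} and the definition of $\mu$, their parameters satisfy
\[
\mu_1^2=\frac{\sqrt\nu}{A_1\sqrt\eta},\qquad\mu_{j+1}^2=\frac{\mu_j}\eta,\qquad A_{j+1}=\eta A_j,\qquad\ell_j=\frac\nu{A_j\mu_j^2}.
\]
Consequently, for $1\le j\le n$,
\begin{equation}\label{scales}
A_j=\nu^{O(\eps_0)},\qquad\mu_j=\nu^{2^{-j-1}+O(\eps_0)},\qquad\ell_j=\nu^{1-2^{-j}+O(\eps_0)},\qquad|I_j|\ge\nu^{O(\eps_0)}.
\end{equation}
If $\eps_0$ is small in terms of $n$ and $N$, then \eqref{mu} holds at each step, so the construction is legitimate. The thicknesses $\ell_j$ are close to $\nu^{1/2},\nu^{3/4},\nu^{7/8},\dots$. We also take $\eps_0$ so small that, for some $\eps'<\eps$,
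\begin{equation}\label{final}
|I_n|\ge\nu^{\eps'},\qquad A_n/\ell_n\ge\nu^{-1+\eps'}.
\end{equation}

Let $\vartheta$ be a smooth function of $t/T$ that vanishes for $t\le T/2$ and equals one for $t\ge3T/4$. Define
\[
\psi=\Psi+\vartheta\,(\Psi_n-\Psi_1)\qquad\text{on }(0,T]\times\overline\Omega .
\]
For $t\ge3T/4$ we have $\psi=\Psi_n$, and $\cN(\psi)-\cN(\Psi)$ has $C^N$ norm at most $n\nu$ by \eqref{newbounds}. The time scales $\ell_j/A_j$ decrease with $j$ and are at most $\eta T$. So for $t\le3T/4$, by \eqref{newbounds} again, every derivative of $\Psi_n-\Psi_1$ is smaller than any power of $\nu$. On $[T/2,3T/4]$, each derivative of $\Psi$ is bounded by a power of $\nu^{-1}$. It follows that all derivatives of $\cN(\psi)$ of order at most $N$ are bounded by $Ct$ on $(0,T]$.

The field $u=\nabla^\perp\psi$ has bounded gradient for each $\nu$, and it tends to $u_0$ uniformly as $t\to0$. It is therefore the solution of \eqref{NS} with the force \eqref{force}. By (i) and \eqref{newbounds}, $\|u-u_0\|_{L^\infty([0,T]\times\Omega)}\to0$ as $\nu\to0$.

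The strip $0\le d\le\nu$ is, in the variables of the last layer, $0\le z\le A_n\mu_n^2$, and $A_n\mu_n^2\to0$. In this strip, at $s=0$ and for $\theta\in I_n$, (L1), (L2) and \eqref{geo} give $\Delta\Psi_n=V_n'(z)+o(1)$. Here $V_n$ is the profile of $\Psi_n$, and $V_n'(0)$ has a nonzero limit by \eqref{newpar}. In the original variables this means that $|\omega|\ge cA_n/\ell_n$ there. With \eqref{final}, we get \eqref{cascade} for $I=I_n$.

It remains to replace the force by an element of $\cF$. Extended by zero to $t<0$, it is of class $C^N$ on $(-\infty,T]\times\overline\Omega$, with norm at most $CT$. A reflection of order $N$ across $t=T$ extends it to $t\le1$, with norm at most $C'T$. By translation in time and smoothing, the extension is a limit in $C^N$ of elements of $\cF$. All the inequalities in the theorem are strict, so by \eqref{cont} they hold for a close enough approximation. \qed

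\subsection{Proof of Theorem \ref{theo-main}}

For $j\ge1$, let $\cG_j$ be the set of $f\in\cF$ for which there exist $\nu,t\in(0,1/j)$ with
\[
\|u_\nu-u_0\|_{L^\infty([0,t]\times\Omega)}<1/j,\qquad\cW_\nu(t)>\nu^{1/j},\qquad\cD_\nu(t)>\nu^{1/j}.
\]
By \eqref{cont}, $\cG_j$ is open.

To see that it is dense, recall that the forces vanishing near $t=0$ are dense in $\cF$. Let $g\in\cF$ vanish on $[0,t_0]$, and let $N\ge1$ and $\eps<\min(t_0,\frac1{4j})$ be given. Take $f$ and $T$ from Theorem \ref{theo-cascade}, with $\nu$ small. The solutions with forces $f$ and $g+f$ agree up to time $T$. By \eqref{cascade}, and because $|\omega|^2\le2|\nabla u|^2$ and $J\ge\frac12$,
\[
\cW_\nu(T)\ge\nu^{2\eps},\qquad\cD_\nu(T)\ge\tfrac14\nu^{3\eps}.
\]
So $g+f\in\cG_j$, while $\|f\|_{C^N}<\eps$. This proves density.

By Baire's theorem, $\cG=\bigcap_j\cG_j$ is a dense $G_\delta$ set. For $f\in\cG$, let $(\nu_j,t_j)$ be as in the definition of $\cG_j$. This gives the uniform convergence and the lower bounds in \eqref{main}. The velocities are then uniformly bounded on $[0,t_j]$, and Theorem \ref{theo-upper} gives
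\[
\cW_{\nu_j}(t_j)+\cD_{\nu_j}(t_j)\le C_\kappa\nu_j^{-\kappa}\qquad\text{for every }\kappa>0 .
\]
This proves \eqref{main}. The last assertion of the theorem follows because $t_j\to0$. \qed

\end{document}
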